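\documentclass{amsart}
\usepackage{amssymb, enumerate, colonequals}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\ce{\colonequals}
\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\dlog{\operatorname{dlog}}
\def\ld{\operatorname{ld}}
\def\lct{\operatorname{lct}}
\def\res{\operatorname{res}}
\def\dv{\operatorname{div}}
\def\gr{\operatorname{gr}}
\def\fraka{\mathfrak{a}}
\def\frakm{\mathfrak{m}}
\def\frakp{\mathfrak{p}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calG{\mathcal{G}}
\def\calK{\mathcal{K}}
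\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calR{\mathcal{R}}
\def\calY{\mathcal{Y}}
\def\Aff{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\Gm{\mathbb{G}_m}
\def\FF{\mathbb{F}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\begin{document}
\title[Frobenius lifts on log terminal singularities]{Log terminal singularities that admit Frobenius lifts are finite quotients of toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeffries and Singh showed that classical invariant rings do not admit a lift of the Frobenius endomorphism modulo $p^2$, apart from a few that are toric up to a finite group. We prove that this is a general phenomenon: a complex affine variety of klt type has Frobenius lifts for a dense set of primes if and only if it is \'etale locally a finite quotient of a toric variety. It follows that the invariant ring of a connected semisimple group has such lifts only when it is a polynomial ring. We also determine the characteristic zero singularities of direct summands of polynomial rings over $\ZZ$, and the projective varieties of Fano type that have Frobenius lifts for a dense set of primes.
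\end{abstract}
\maketitle

\section{Introduction}

A scheme over an algebraically closed field $k$ of characteristic $p>0$ is \emph{$F$-liftable} if it has a flat lift over $W_2(k)$ to which the Frobenius morphism extends. Affine space is $F$-liftable, and a Frobenius lift modulo $p^2$ passes to direct summands, see~\cite[Lemma~4.1]{Zd} and \cite[Proposition~2.2]{JS}. Hence affine toric varieties are $F$-liftable, as are their quotients by finite groups of order prime to $p$.

A complex variety $X$ has a model over a finitely generated $\ZZ$-algebra $A\subset\CC$. We say that $X$ has \emph{dense} (respectively, \emph{open}) \emph{$F$-liftable type} if the geometric fibers over a dense (respectively, dense open) set of closed points of $\Spec A$ are $F$-liftable. In their work on lifting differential operators, Jeffries and Singh \cite[Theorem~1.4]{JS} determined which generic determinantal, Pfaffian, and symmetric determinantal rings admit Frobenius lifts. Those that do are toric, or are invariant rings of $\mathrm{O}_2$, a finite extension of a torus. They deduced that the others, though direct summands of polynomial rings over $\QQ$, are not direct summands of any polynomial ring over $\ZZ$.

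Invariant rings of reductive groups over $\CC$, and more generally finitely generated direct summands of polynomial rings, are of klt type \cite{Zh}. Thus the calculations in \cite{JS} lead to:

\begin{question}
\label{question}
Which invariant rings admit Frobenius lifts? More generally, which singularities of klt type do?
\end{question}

We answer Question~\ref{question} in all dimensions: the examples in the first paragraph are the only ones. A quasi-finite morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one.

\begin{theorem}
\label{theorem:main}
Let $X$ be a complex affine variety of klt type. The following are equivalent:
\begin{enumerate}[\,\rm(a)]
\item\label{main:a} $X$ has dense $F$-liftable type.
\item\label{main:b} $X$ has open $F$-liftable type.
\item\label{main:c} Each point of $X$ has an \'etale neighborhood with a finite quasi-\'etale Galois cover that is \'etale locally toric.
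\item\label{main:d} \'Etale locally, $X$ has a model over a finitely generated $\ZZ$-algebra $A$ whose coordinate ring is a direct summand of a smooth $A$-algebra.
\end{enumerate}
\end{theorem}

Earlier classifications concern surfaces or isolated complete intersections. Zdanowicz \cite{Zd} proved that ordinary double points of dimension at least four are not $F$-liftable for $p$ odd. Kawakami and Witaszek \cite{KW} treated isolated rational hypersurface singularities of dense $F$-liftable type, and Kawakami and Takamatsu \cite{KT2} recently classified the $F$-liftable isolated complete intersections of dimension at least three. The papers \cite{Zd,JS,KT2} work with a single prime; our theorem says nothing about any particular prime. The klt hypothesis is needed: cusp singularities, for example, are $F$-liftable \cite{KT1}.

The next two results extend \cite[Theorem~1.4 and Corollary~1.5]{JS}, for large primes, beyond the classical families.

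\begin{corollary}
\label{corollary:semisimple}
Let $V$ be a finite dimensional representation of a connected semisimple complex group $G$. Then $\CC[V]^G$ has dense $F$-liftable type if and only if it is a polynomial ring.
\end{corollary}

\begin{corollary}
\label{corollary:summand}
Let $R$ be a finitely generated $\ZZ$-algebra such that $R\otimes_\ZZ\ZZ_p$ is a direct summand of a polynomial ring over the $p$-adic integers $\ZZ_p$ for infinitely many $p$. Then $\Spec R\otimes_\ZZ\CC$ is \'etale locally a finite quotient of a toric variety.
\end{corollary}

Achinger, Witaszek, and Zdanowicz \cite{AWZ} conjectured that simply connected smooth projective $F$-liftable varieties are toric, and related this to the problem of Occhetta and Wi\'sniewski on smooth images of toric varieties. Passing to cones gives characteristic zero versions in which singularities are allowed:

\begin{corollary}
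\label{corollary:projective}
Let $Y$ be a normal complex projective variety. If $Y$ is of Fano type and has dense $F$-liftable type, then it has a finite quasi-\'etale Galois cover that is toric. This applies whenever $Y$ is the image of a projective toric variety under a surjective morphism.
\end{corollary}

The work of Braun \cite{Br} and Braun--Moraga \cite{BM} reduces Theorem~\ref{theorem:main} to showing that certain factorial singularities are smooth, Theorem~\ref{theorem:smooth}. The difficulty is that a Frobenius lift need not be related to any torus action, even on affine space. Our approach is to study the valuations along which the lift has only logarithmic poles. We prove that such a valuation yields a torus action, and that a rational curve that is not free yields such a valuation. This reduces a minimal counterexample to the cone over a Fano orbifold on which every rational curve is free, where an argument modeled on Mori's \cite{Mo} applies. The use of Frobenius fixed forms goes back to Mehta and Srinivas \cite{MS}, and their use along rational curves to \cite{AWZ}; other borrowed ideas are credited where they occur.

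In \S\ref{section:preliminaries} we set up notation and reduction modulo $p$. Vector fields are constructed from valuations in \S\ref{section:fields}, and from de Rham cohomology in \S\ref{section:isolated}. Rational curves are the subject of \S\ref{section:nonfree} and \S\ref{section:free}. Theorem~\ref{theorem:main} is proved in \S\ref{section:proof}, and the corollaries in \S\ref{section:applications}.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Cartier splittings}
\label{subsection:cartier}

Let $X$ be a normal variety of dimension $n$ over an algebraically closed field of characteristic $p$, with function field $K$, and let $C$ be the Cartier operator. A \emph{Cartier splitting} is an additive map $\xi$ from $\Omega_K$ to the closed $1$-forms, with
\[
\xi(a\alpha)=a^p\xi(\alpha)\qquad\text{and}\qquad C\circ\xi=\mathrm{id}.
\]
It is \emph{regular} on $X$ if it preserves $\Omega_X$ on the smooth locus; this can be checked in codimension one. A Frobenius lift $\widetilde F$ gives the regular Cartier splitting $\widetilde F^*/p$, see \cite{BTLM}.

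The map $\xi$ extends to separable algebraic extensions of $K$, and multiplicatively to forms of higher degree, where it remains a section of $C$. Given an $n$-form $\omega\neq0$, define $s\in K$ and $\phi\colon K\to K$ by
\[
\xi(\omega)=s\omega\qquad\text{and}\qquad C(g\,\xi(\omega))=\phi(g)\,\omega.
\]
When the canonical sheaf is trivial, we always take $\omega$ to be a generator. Since $s\neq0$, the linear map $F^*\Omega_K\to\Omega_K$ given by $\xi$ is bijective. Hence, over a separable closure, the \emph{fixed forms} $\alpha=\xi(\alpha)$ are an $\FF_p$-structure on the $1$-forms. They are fixed by $C$, so they have a basis $\dlog u_1,\dots,\dlog u_n$. The map $\phi$ is independent of $\omega$; it sends $1$ to $1$, and kills the other monomials $u^a$ with $0\le a_i<p$.

For $h\in K$, there is a unique element $\delta(h)\in\ker\phi$ with
\begin{equation}
\label{equation:delta}
\xi(dh)=h^{p-1}dh+d\delta(h),\qquad\text{so that}\quad \xi(\dlog h)=\dlog h+d\big(\delta(h)/h^p\big).
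\end{equation}
If $\xi$ is regular on $X$, then $\phi$ is a Frobenius splitting of $X$, and $\delta$ preserves $\calO_X$.

Given a rational vector field $\eta$ and a map $\psi\in\Hom_K(F^e_*K,K)$, define a rational vector field $\psi\star\eta$ by
\[
\langle\alpha,\ \psi\star\eta\rangle\ce\psi\big(\langle\xi^e(\alpha),\ \eta\rangle\big).
\]
If $\xi$, $\psi$, and $\eta$ are regular on $X$, then so is $\psi\star\eta$.

\subsection{Compatible valuations}

All valuations are divisorial. For a valuation $v$ of $K$, let $\Omega_v$ be the $\calO_v$-lattice spanned by the forms $\dlog h$. This lattice and its exterior powers extend $v$ to forms. If $\omega$ generates the canonical sheaf at the center of $v$, then $v(\omega)$ is the log discrepancy $\ld(v)$.

If $\dlog y_1,\dots,\dlog y_n$ is a basis of $\Omega_v$, then the leading forms of the $y_i$ are a $p$-basis of $\gr_vK$, so
\begin{equation}
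\label{equation:orthogonal}
v\Big(\sum_{0\le a_i<p}g_a^p\,y^a\Big)\ =\ \min_a\ v(g_a^p\,y^a).
\end{equation}
It follows that $v(C\beta)\ge v(\beta)/p$ for each $n$-form $\beta$, and that each $g\in K$ with $v(dg)\ge m$ is the sum of a $p$-th power and an element of value at least $m$. The first of these gives
\begin{equation}
\label{equation:lc}
v(s)\ \le\ (p-1)\ld(v).
\end{equation}

We say that $v$ is \emph{compatible} if $\xi(\Omega_v)\subseteq\Omega_v$. In that case equality holds in~\eqref{equation:lc}, so $v(\phi(g))\ge v(g)/p$. Using~\eqref{equation:delta}, one then obtains
\begin{equation}
\label{equation:compatible}
v(\delta(h))\ge p\,v(h),\qquad\text{and}\qquad\res\xi(\alpha)=(\res\alpha)^p\quad\text{for }\ \alpha\in\Omega_v.
\end{equation}
For $\xi$ regular, a prime divisor $\dv(t)$ is compatible precisely if $t^p$ divides $\delta(t)$.

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}
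\label{subsection:reduction}

Fix a finitely generated $\ZZ$-algebra $A\subset\CC$, a dense set of closed points of $\Spec A$, and an ultrafilter on this set that contains its intersection with each nonempty open set. The ultraproduct of the algebraic closures of the residue fields contains $A$, is algebraically closed, and has the cardinality of $\CC$. We identify it with $\CC$, compatibly with $A$.

Every object of finite type over $\CC$ now has reductions, defined for almost all of the chosen points. We denote these by the same symbol, and say that a statement holds \emph{modulo $p$} if it holds for almost all of them. By \L o\'s's theorem, a constructible condition holds over $\CC$ if and only if it holds modulo $p$, and $p$ exceeds any integer that is defined in characteristic zero. A choice of one point on each reduction of a variety is the same as a complex point. Hence we may choose a complex point whose reductions avoid given proper closed subsets, however those depend on $p$. Varieties of klt type are strongly $F$-regular modulo $p$, see \cite{Ha,Ta}.

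A normal complex variety is \emph{liftable} if it has a regular Cartier splitting modulo $p$. The objects $\xi$, $s$, $\phi$, and $\delta$ exist only modulo $p$. \emph{Unless stated otherwise, varieties and valuations are defined over $\CC$}, and a valuation is called compatible if it is so modulo $p$.

Suppose $K_0\subseteq K$ are complex function fields, and $v$ restricts to a nontrivial valuation $v_0$ of $K_0$. Then $\Omega_{v_0}\otimes\calO_v$ is a direct summand of $\Omega_v$, and this persists modulo $p$. Consequently, if $\xi$ preserves $\Omega_{K_0}$ and $v$ is compatible, then $v_0$ is compatible.

\subsection{Covers and Cox rings}

A \emph{germ} $(X,x)$ is a pointed variety up to \'etale localization; divisor class groups and covers refer to its henselization. It is \emph{simply connected} if it has no nontrivial finite quasi-\'etale cover. A \emph{cone} is the spectrum of an $\NN$-graded ring $R$ with $R_0=\CC$. When $R$ is $\ZZ$-graded, $\xi$ is \emph{homogeneous} if it multiplies degrees by $p$; equivalently, $\delta(R_i)\subseteq R_{pi}$.

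\begin{lemma}
\label{lemma:permanence}
Let $X=\Spec R$ be of klt type.
\begin{enumerate}[\,\rm(a)]
\item\label{perm:a} A regular Cartier splitting on $X$ is regular on each variety quasi-\'etale over $X$. If $X$ is \'etale locally liftable, then it is liftable.
\item\label{perm:b} If $X$ is liftable and $R$ is $\ZZ$-graded, then $X$ has a homogeneous regular Cartier splitting. It restricts to one on $\Spec R_0$.
\item\label{perm:c} For Weil divisors $D_1,\dots,D_r$, a regular Cartier splitting on $X$ extends to a homogeneous one on $\Spec\bigoplus_{k\in\ZZ^r}\calO_X(\sum k_iD_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion in \eqref{perm:a} is clear. Let $Z\subseteq F_*\Omega^{[1]}_X$ be the sheaf of closed reflexive forms. A regular splitting exists if and only if the identity lies in the image of $\Hom(\Omega_X^{[1]},Z)\to\End(\Omega_X^{[1]})$. This map commutes with \'etale base change, and respects gradings, which proves \eqref{perm:a} and the first part of \eqref{perm:b}. The second part holds since $\delta(R_0)\subseteq R_0$.

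The ring in \eqref{perm:c} is finitely generated by \cite{BCHM}. Using \eqref{perm:a}, replace the $D_i$ by multiples that are Cartier on an open set $U$ whose complement has codimension at least three. Modulo $p$, the sheaf $B\cong F_*\calO_X/\calO_X$ of exact forms is a direct summand of $F_*\calO_X$, hence is Cohen--Macaulay, so $H^1(U,B)=0$. If $t_a$ are local generators of $\calO(D_i)$, the cocycle $\xi(\dlog(t_a/t_b))-\dlog(t_a/t_b)$ has values in $B$, and so equals $dg_a-dg_b$. Set $\xi(\dlog t_a)\ce\dlog t_a+dg_a$.
\end{proof}

\section{Vector fields via compatible valuations}
\label{section:fields}

In this section $X=\Spec R$ is normal, $x\in X$ is a closed point, and $\xi$ is regular on $X$.

\subsection{Two sources of compatible valuations}

\begin{lemma}
\label{lemma:sources}
In each case below, there is a compatible valuation whose center contains $x$.
\begin{enumerate}[\,\rm(a)]
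\item\label{sources:a} $\Gm$ acts nontrivially on $X$, fixing $x$, and $\xi$ is homogeneous.
\item\label{sources:b} $X$ is of klt type, and has a divisor $D$ that is not $\QQ$-Cartier at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{sources:a}, we may assume that $R_{>0}\neq0$. Choose $N$ with $R_{kN}=R_N^k\neq0$ for all $k\ge1$. Set $I\ce R_NR$, and let $v$ be a Rees valuation of $I$ whose center contains $x$. The residue field of $v$ is algebraic over the field generated by $R$ and the ratios of those $h\in R_N$ with $v(h)=v(I)$. Hence $\Omega_v$ is spanned by $dR$ and the corresponding forms $\dlog h$. Since $\delta(h)\in R_{pN}\subseteq I^p$, compatibility follows from~\eqref{equation:delta}.

For \eqref{sources:b}, set $S\ce\bigoplus_{k\in\ZZ}\calO_X(kD)$. For $k\neq0$, the ideal $S_kS_{-k}$ of $R$ is nonzero and vanishes at $x$, so $\Spec S$ has a fixed point over $x$. Apply \eqref{sources:a} to $S$, using Lemma~\ref{lemma:permanence}\,\eqref{perm:c}. The resulting valuation is positive on $S_NS_{-N}$, so it restricts to the desired valuation on $X$.
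\end{proof}

\subsection{Log canonical places}
\label{subsection:places}

Assume in this subsection that $X$ is klt, and factorial at $x$. We shrink $X$ around $x$ as needed, so that the canonical sheaf has a generator $\omega$. Set $\fraka_m(v)\ce\{h\in R\mid v(h)\ge m\}$.

\begin{lemma}
\label{lemma:finite}
Let $v$ be a compatible valuation whose center contains $x$. Then $\bigoplus_m\fraka_m(v)$ is finitely generated.
\end{lemma}

\begin{proof}
Write $\fraka_m\ce\fraka_m(v)$ and $\ell\ce\ld(v)$. Let $w$ be any valuation over $X$. Choose $y_i\in R$ such that the $\dlog y_i$ are a basis of $\Omega_w$, and set $y\ce y_1\cdots y_n$. Fix an integer $k>2$, and work modulo $p$. By~\eqref{equation:orthogonal}, there is a monomial $y^b$ with $1\le b_i\le p$ such that $\beta\ce y^bs^k\omega$ satisfies $w(C\beta)=w(\beta)/p$. Write $C\beta=h\omega$ with $h\in R$. Since $p>k$, the inequality~\eqref{equation:lc} for $w$, and the corresponding equality for $v$, give
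\[
w(h)\le k\ld(w)+w(y)\qquad\text{and}\qquad v(h)\ge(k-2)\ell.
\]
Hence $w(\fraka_{(k-2)\ell})\le k\ld(w)+w(y)$ modulo $p$, and therefore over $\CC$. Letting $k$ grow, we get $\ell\,w(\fraka_\bullet)\le\ld(w)$, where $w(\fraka_\bullet)\ce\lim w(\fraka_m)/m$. By the valuative formula \cite{BFFU},
\[
\lim_m\ m\lct(\fraka_m)\ =\ \inf_w\frac{\ld(w)}{w(\fraka_\bullet)}\ \ge\ \ell.
\]
So $v$ has log discrepancy less than one for some klt pair $(X,\fraka_m^c)$. By \cite{BCHM}, there is a projective birational morphism $Y\to X$ on which $v$ is a relatively anti-ample prime divisor. The assertion follows.
\end{proof}

Consider pairs $(X,\fraka^c)$ of the following two kinds:
\begin{enumerate}[\,\rm(i)]
\item $\fraka=\fraka_m(v)$ and $c=\ld(v)/m$, for $v$ as in Lemma~\ref{lemma:finite} and $m$ sufficiently divisible;
\item $\fraka=(t_1\cdots t_k)$ and $c=1$, for $k\ge1$ distinct compatible prime divisors $\dv(t_i)$ through $x$.
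\end{enumerate}

\begin{lemma}
\label{lemma:places}
Such a pair is log canonical, and each of its log canonical places is compatible.
\end{lemma}

\begin{proof}
Let $Y$ be the normalized blowup of $\fraka$. The crepant pullback of the pair is $(Y,E)$, where $E$ is a reduced $\QQ$-Cartier divisor with compatible components. Modulo $p$, the map $\xi$ preserves $\Omega_Y(\log E)$ in codimension one, and its determinant vanishes along the effective $\QQ$-Cartier divisor
\[
D\ce\dv(s)-(p-1)\,c\dv(\fraka\calO_Y).
\]
For each valuation $w$,~\eqref{equation:lc} gives $0\le w(D)\le(p-1)(\ld(w)-c\,w(\fraka))$. Hence the pair is log canonical, and $Y$ is klt.

If $w$ is a log canonical place, then $w(D)=0$. Thus $D$ misses the generic point $\zeta$ of the center of $w$ on $Y$, and $w(s)=(p-1)\ld(w)$. The Galois extension of $K$ generated by the fixed forms is unramified in codimension one near $\zeta$. As $Y$ is strongly $F$-regular, its inertia groups over $\zeta$ have order prime to $p$ by \cite{CST}. So an extension $w'$ of $w$ is tamely ramified, and $\Omega_{w'}=\Omega_w\otimes\calO_{w'}$. The fixed forms $\dlog u_i$ lie in $\Omega_{w'}$. Their product is $g\omega$ with $g^{p-1}s=1$, which has value zero. They therefore form a basis of $\Omega_{w'}$, and $w$ is compatible.
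\end{proof}

\begin{proposition}
\label{proposition:euler}
Let $W$ be the minimal log canonical center through $x$ of a pair as above. Then the pair has a log canonical place $w$ with center $W$, such that:
\begin{enumerate}[\,\rm(a)]
\item\label{euler:a} There is a vector field $\eta$ on $X$ with $w\big(\eta(h)-w(h)h\big)>w(h)$ for all nonzero $h\in R$.
\item\label{euler:b} The $\NN$-graded ring $S\ce\gr_wR$ is finitely generated, $\Spec S_0=W$, and the germs $(X,x)$ and $(\Spec S,x)$ are isomorphic.
\item\label{euler:c} Taking leading forms, $\xi$ induces a homogeneous regular Cartier splitting on $\Spec S$.
\end{enumerate}
\end{proposition}

\begin{proof}
By tie breaking \cite[\S8.7]{Ko}, some log canonical place $w$ with center $W$ is the unique log canonical place of a log canonical pair $(X,\Gamma)$. The ring $\calR\ce\bigoplus_{m\in\ZZ}\fraka_m(w)\tau^{-m}$ is finitely generated by \cite{BCHM}, and $S=\calR/\tau\calR$.

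We claim that $(\Spec\calR,\dv\tau)$ is plt. Adding the strict transform of $\Gamma\times\Aff^1$ makes this pair crepant to $(X\times\Aff^1,\ \Gamma\times\Aff^1+X\times0)$. The latter is log canonical, and its log canonical places are the monomial valuations that are $aw$ on $X$ and $b$ on $\tau$. The log canonical sheaf of $(\Spec\calR,\dv\tau)$ is generated by $\tau^{-\ld(w)}\omega\wedge\dlog\tau$, on which such a valuation has value $(a-b)\ld(w)$. This is zero only for $\dv\tau$, proving the claim. Thus $\calR$ and $S$ are Gorenstein and klt.

Choose a rational vector field $\eta_0$ with $\langle\alpha,\eta_0\rangle\equiv\res\alpha \bmod\frakm_w$ for $\alpha\in\Omega_w$, and a nonzero $r\in R$ with $r\eta_0$ regular. Set $r'\ce r\tau^{-w(r)}$. Modulo $p$, the ring $S$ is strongly $F$-regular, so some map $F^e_*S\to S$ sends $r'$ to $1$. Since $\calR$ is Gorenstein, this lifts to $\Psi\colon F^e_*\calR\to\calR$. Taking a homogeneous component, we may assume that $\psi(g)\ce\Psi(r'g)$ maps $K$ to $K$. Then
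\[
\psi(r^{-1}R)\subseteq R,\qquad\psi(\calO_w)\subseteq\calO_w,\qquad\psi(\frakm_w)\subseteq\frakm_w,\qquad\psi(1)\equiv1\bmod\frakm_w.
\]
By the first of these, $\psi\star\eta_0$ is regular on $X$. As $w$ is compatible,~\eqref{equation:compatible} gives $\langle\xi^e(\alpha),\eta_0\rangle\equiv\langle\alpha,\eta_0\rangle^{p^e}$, and hence $\langle\alpha,\psi\star\eta_0\rangle\equiv\res\alpha$, for $\alpha\in\Omega_w$. So, modulo $p$, the element $\eta_0$ of the finitely generated module $r^{-1}T_X$ lies in the sum of $T_X$ and the submodule of fields that map $\Omega_w$ into $\frakm_w$. The same then holds over $\CC$, which is \eqref{euler:a}.

The field $\eta$ is diagonalizable on each $R/\fraka_m(w)$, and its eigenspaces split the filtration. Hence $R$ and $S$ have isomorphic completions along $W$, and \eqref{euler:b} follows by Artin approximation \cite{Ar}. Finally, \eqref{euler:c} follows from~\eqref{equation:delta} and~\eqref{equation:compatible}.
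\end{proof}

\subsection{Vector fields along subvarieties}

\begin{lemma}
\label{lemma:generic}
Let $X$ be klt, $Z\subseteq X$ a subvariety, and $\alpha$ a K\"ahler $1$-form on $X$ whose restriction to $Z$ is generically nonzero. Then $\langle\alpha,\eta\rangle|_Z\neq0$ for some vector field $\eta$ on $X$.
\end{lemma}

\begin{proof}
Torsion forms restrict to zero at the generic point of $Z$, as one sees on a resolution. So restriction is defined on $M\ce\Omega_R/\text{torsion}$. Work modulo $p$, and let $\frakp$ be the ideal of $Z$. By~\eqref{equation:delta}, $\xi$ preserves $M$, and $C(\xi(\beta)|_Z)=\beta|_Z$ for $\beta\in M$. Hence $\xi^e(\alpha)\notin\frakp M_\frakp$ for every $e$.

Suppose $\langle\alpha,\eta\rangle\in\frakp$ for all $\eta$. Applying this to the fields $\psi\star\eta$, we see that each $\langle\xi^e(\alpha),\eta\rangle$ lies in
\[
I_e\ce\{g\in R_\frakp\ \mid\ \psi(g)\in\frakp R_\frakp\ \text{ for all }\psi\in\Hom(F^e_*R,R)\}.
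\]
By strong $F$-regularity and Chevalley's lemma, $I_e$ is eventually contained in any given power of $\frakp R_\frakp$. Generators of $T_X$ embed $M$ in a free module, so the Artin--Rees lemma gives $\xi^e(\alpha)\in\frakp M_\frakp$ for $e\gg0$, a contradiction.
\end{proof}

\begin{proposition}
\label{proposition:fibration}
Suppose that $R$ is $\NN$-graded, $\xi$ is homogeneous, $x$ lies in the fixed locus $X_0\ce\Spec R_0$, and the germ $(X,x)$ is klt, factorial, and simply connected.
\begin{enumerate}[\,\rm(a)]
\item\label{fib:a} The germ $(X_0,x)$ is liftable, klt, factorial, and simply connected.
\item\label{fib:b} Suppose $X_0$ is smooth of positive dimension, and all vector fields on $X$ vanish at $x$. Then, after \'etale localization on $X_0$, there is a compatible prime divisor $\dv(t)$ on $X$, passing through $x$, with $t\in R_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
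We localize on $X_0$ as needed. Homogeneous height one primes of $R$ are principal, and the factors of an element of $R_0$ lie in $R_0$. Hence $X_0$ is factorial, and a prime divisor of $X$ that does not dominate $X_0$ is the scheme theoretic preimage of a prime divisor of $X_0$. In particular, the retraction $X\to X_0$ is smooth in codimension one. A quasi-\'etale cover of $X_0$ thus pulls back to one of $X$, which is trivial; restricting to $X_0$, the original cover is trivial. The direct summand $R_0$ is of klt type \cite{Zh}, hence klt. This proves \eqref{fib:a}.

Let $\calN\subseteq T_{X_0}$ be the image of the degree zero vector fields on $X$. It has full rank by Lemma~\ref{lemma:generic}. Let $s_0$ and $\phi_0$ be the objects attached to $\xi$ on $X_0$. Then $s/s_0$ is the determinant of $\xi$ on $\Omega_{X/X_0}$ in codimension one, so it lies in $R$. Hence $g\mapsto\phi(g/s_0)$ is a map $F_*R\to R$. By the description of $\phi$ in terms of fixed forms, it restricts to $g\mapsto\phi_0(g/s_0)$, which generates $\Hom(F_*R_0,R_0)$. So every $\psi\in\Hom(F_*R_0,R_0)$ extends homogeneously to $R$, and therefore $\psi\star\calN\subseteq\calN$. Since $R_0$ is regular, this says that for each rational $1$-form $\alpha$ on $X_0$, and each ideal $I$ in a local ring of $X_0$,
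\begin{equation}
\label{equation:stable}
\langle\alpha,\calN\rangle\subseteq I\quad\implies\quad\langle\xi(\alpha),\calN\rangle\subseteq I^{[p]}.
\end{equation}

By hypothesis, the support of $T_{X_0}/\calN$ has a component $Z$ through $x$. Let $q$ be a general point of $Z$, and choose a coordinate $y$ at $q$ with $\langle dy,\calN\rangle\subseteq\frakm_q$. Suppose there is a function $u$ vanishing on $Z$, with $dy$ and $du$ independent at $q$. Then $u^NT_{X_0}\subseteq\calN$ near $q$ for some $N$ independent of $p$, so~\eqref{equation:stable} gives $u^N\xi(dy)\in\frakm_q^{[p]}\Omega_{X_0}$. This is false, since $y^{p-1}dy$ occurs with coefficient one in the expansion of $\xi(dy)$.

Thus $Z$ is a divisor, and $\calN$ is generically tangent to it. At the generic point of $Z$, the lattice $\calN^\vee$ contains $\Omega_{X_0}(\log Z)$, and is preserved by $\xi$ in view of~\eqref{equation:stable}. If $\calN^\vee/\Omega_{X_0}$ has length $\ell$, then $s_0$ vanishes to order at least $(p-1)\ell$, so $\ell=1$ by~\eqref{equation:lc}. Hence $\calN^\vee=\Omega_{X_0}(\log Z)$, and $Z$ is compatible. An equation $t$ for a branch of $Z$ at $x$ has $\delta(t)\in t^pR_0$, as required.
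\end{proof}

\subsection{Fixed vector fields}

\begin{lemma}
\label{lemma:fixed}
Let $X$ be a klt cone that is simply connected at its vertex, with $\xi$ homogeneous.
\begin{enumerate}[\,\rm(a)]
\item\label{fixed:a} Modulo $p$, let $\calE$ be a graded torsion-free quotient of $\Omega_X(\log B)$ of rank $r$, where $B$ is a reduced homogeneous divisor, possibly zero. If $\xi$ induces an isomorphism $F^*\calE\to\calE$ in codimension one, then $\calE^\vee$ contains $r$ independent commuting vector fields $\theta$ of degree zero, with $\theta^p=\theta$.
\item\label{fixed:b} If $X$ has $r$ such vector fields modulo $p$, then a torus of rank $r$ acts faithfully on $X$ over $\CC$, preserving the grading.
\end{enumerate}
\end{lemma}

\begin{proof}
The fixed sections of $\calE$ form a $\Gm$-equivariant \'etale $\FF_p$-local system outside a subset of codimension two, hence on the smooth locus. By equivariance, its monodromy group is the local monodromy group at the vertex, which has order prime to $p$ by \cite{CST}. The smooth locus is simply connected over $\CC$, so this group is trivial by specialization of the tame fundamental group \cite[XIII]{SGA1}. A basis dual to the fixed sections consists of invariant fields $\theta$ with $\langle\xi(\alpha),\theta\rangle=\langle\alpha,\theta\rangle^p$. These satisfy $\theta(u_i)\in\FF_p\,u_i$ for the $p$-basis $u_i$ of \S\ref{subsection:cartier}, which proves \eqref{fixed:a}.

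The vector fields of degree zero form a finite dimensional Lie algebra, acting faithfully on a sum of finitely many graded components of $R$. Containing $r$ independent commuting semisimple elements is a constructible condition, so \eqref{fixed:b} follows.
\end{proof}

\section{Isolated non-quotient singularities}
\label{section:isolated}

In the absence of compatible valuations we obtain a torus action from de Rham cohomology. The vanishing used below adapts arguments of Kawakami--Witaszek \cite{KW} and Friedman--Laza \cite{FL} for isolated singularities; the algebraization follows Hauser--M\"uller \cite{HM}.

\begin{proposition}
\label{proposition:isolated}
Let $(X,x)$ be a liftable factorial klt germ of dimension $n\ge3$, with quotient singularities away from $x$. Then it has an affine representative with a nontrivial $\Gm$-action fixing $x$.
\end{proposition}

\begin{proof}
Let $U$ be the canonical smooth Deligne--Mumford stack of $X\setminus\{x\}$. Using \cite[\S5]{Kr} and resolution, extend it to a smooth stack $\calY$, whose coarse space is projective over $X$, such that $E\ce\calY\setminus U$ is a simple normal crossing divisor. Write $L^j\ce\Omega^j_\calY(\log E)$ and $G^j\ce L^j(-E)$. We use the following facts, see \cite{St1,St2}; de Rham cohomology is taken over the analytic germ.
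\begin{enumerate}[\,\rm(1)]
\item $H^i(G^j)=0$ for $i+j>n$. Dually, $H^i_E(L^j)=0$ for $i+j<n$. The first statement, and hence the second, also holds modulo $p$.
\item The complex $G^\bullet$ has zero hypercohomology, since it resolves the extension by zero of the constant sheaf on $U$.
\item The Hodge spectral sequence of $L^\bullet|_E$ degenerates at the first page.
\end{enumerate}

We prove by induction on $j$ that $H^i(G^j)=0$ for all $i>0$. If $i+j=n$, no nonzero differential of the spectral sequence for $G^\bullet$ leaves $H^i(G^j)$, by (1), and none arrives, by induction. So the group is zero by (2).

Suppose $i+j<n$. By (3), a class in $H^{i-1}(L^j|_E)$ lifts to $\mathbb{H}^{i+j-1}(L^{\ge j}|_E)$. The obstruction to lifting it further to $L^{\ge j}$ lies in
\[
\mathbb{H}^{i+j}(G^{\ge j})\ \cong\ \mathbb{H}^{i+j-1}(G^{<j}),
\]
which is zero by induction. Hence $H^i(G^j)\to H^i(L^j)$ is injective. This persists modulo $p$, where (1) then shows that $H^i(G^j)\to H^i(U,\Omega^j)$ is injective. We show that the latter map is zero.

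As $X$ is factorial, there is an effective divisor $D$ with support $E$ such that $-D$ is relatively ample. After replacing it by a multiple, the sheaves $L^k(-D)$ have no higher cohomology. Work modulo $p$, and let $B^k\subseteq Z^k$ be the boundaries and cycles in the complex $F_*(L^\bullet(-D))$. The coefficients of $D$ are less than $p$, so the Cartier isomorphism reads $Z^k/B^k\cong G^k$, see \cite[\S3]{Ha}. Starting with $B^0=0$, the inductive hypothesis shows successively that $Z^0,B^1,Z^1,\dots,B^j$ have no higher cohomology. Thus $F_*(L^j(-D))/B^j$ has none. Hence the composition
\[
H^i(G^j)\longrightarrow H^i(U,\Omega^j)\xrightarrow{\ C^{-1}\ }H^i(U,F_*\Omega^j/B^j)
\]
is zero. The second map is split injective: as in \cite{BTLM}, a left inverse $\sigma$ of $C^{-1}$ is defined by $\sigma(\beta)\wedge\gamma=C(\beta\wedge\xi(\gamma))$. This completes the induction.

Now (2) implies that $d\colon H^0(G^{n-1})\to H^0(G^n)=\omega_X$ is surjective. Writing a generator as $\omega=d(\iota_\eta\omega)$, we obtain a formal vector field $\eta$ with Lie derivative $L_\eta\omega=\omega$. If $\eta(x)\neq0$, then $X$ is formally a product with a line. Otherwise, $\eta$ is not nilpotent on $\frakm_x/\frakm_x^2$. Indeed, if it were, $L_\eta$ would be topologically nilpotent on the nonzero image of the K\"ahler $n$-forms in $\omega_X$, whereas $L_\eta(g\omega)=(\eta(g)+g)\omega$ would make it unipotent on each $\omega_X/\frakm_x^N\omega_X$. So the semisimple part of $\eta$ is nonzero. In both cases, $\Gm$ acts nontrivially on $\widehat{\calO}_{X,x}$.

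It remains to algebraize the action. Let $f_j$ be equations of $X$ in a minimal embedding. There is a formal change of coordinates $\chi(y)$, with the $y_i$ eigenvectors, such that the ideal $(f_j\circ\chi)$ is generated by eigenvectors $h_k$. Each $h_k$ is a finite sum of monomials of one weight, with coefficients that are power series in invariant monomials $w_1(y),\dots,w_r(y)$. The equality $(f_j\circ\chi)=(h_k)$ is a system of polynomial equations, modulo the elements $w_i-w_i(y)$, in unknown power series. The coefficients above depend only on $w$, and the other unknowns on $(w,y)$. Nested approximation \cite{Po} gives a nearby solution in algebraic power series. The new $h_k$ define the required $\Gm$-variety over an \'etale neighborhood of the origin in $\Spec\CC[y]^{\Gm}$.
\end{proof}

\section{Rational curves that are not free}
\label{section:nonfree}

Let $Q$ be a smooth proper Deligne--Mumford stack of dimension $d$, with projective coarse space and trivial generic stabilizer. Let $\xi$ be a Cartier splitting that is regular on its \'etale charts.

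\begin{proposition}
\label{proposition:nonfree}
If there is a morphism $f\colon\PP^1\to Q$ such that $f^*T_Q$ is not nef, then some chart of $Q$ has a compatible valuation centered on it.
\end{proposition}

Write $f^*\Omega_Q=\bigoplus\calO(\mu_i)$, and set $\mu_i^+\ce\max\{\mu_i,0\}$. The formal neighborhood of the graph of $f$ in $\PP^1\times Q$ has fiber coordinates $x_1,\dots,x_d$ over $\Spec\CC[z]$, and $x_1',\dots,x_d'$ over $\Spec\CC[z^{-1}]$, related by
\begin{equation}
\label{equation:gluing}
x_i'\ =\ z^{\mu_i}\big(x_i+\kappa_i(z,x)\big),\qquad\text{where }\ \kappa_i\in(x)^2.
\end{equation}
Changing both sets of coordinates, one order at a time, we arrange that each term $z^jx^a$ of $\kappa_i$ satisfies
\begin{equation}
\label{equation:normal}
\mu\cdot a-\mu_i\ <\ j\ <\ 0.
\end{equation}

\begin{lemma}
\label{lemma:normal}
Each term $z^jx^a$ of $\kappa_i$ satisfies $\mu^+\cdot a\ge\mu_i$. In particular, it involves a variable $x_k$ with $\mu_k<0$.
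\end{lemma}

\begin{proof}
Suppose not. For a real number $\tau>0$, assign $x_i$ and $dx_i$ the \emph{weight} $w_i\ce\max\{\mu_i,\tau\}$ and the \emph{excess} $w_i-\mu_i$. There is a least $\tau>0$ such that $w\cdot a\ge\mu_i$ for every term of every $\kappa_i$; fix it. Call $x_i$ \emph{high} if $\mu_i\ge\tau$, and \emph{low} otherwise. All terms satisfy $w\cdot a\ge w_i$, and equality holds for a finite nonempty set of terms. For these, $x_i$ is high, and $x^a$ has positive excess by~\eqref{equation:normal}. Let $\epsilon$ be the least such excess, and collect the terms that attain it into a nonzero vector field $\kappa'=\sum\kappa_i'\,\partial_i$.

Work modulo $p$, with coordinates as in~\eqref{equation:normal} that agree with the complex ones to a fixed order exceeding $\max\mu_i/\tau$. We compute with forms relative to $\PP^1$, modulo the ideal $J\ce(x_1^p,\dots,x_d^p)$. The map $\xi$ pulls back to a $p$-linear map on these forms, and $\beta_i\ce\xi(dx_i)$ differs from $x_i^{p-1}dx_i$ by an exact form. Modulo $J$ one has $\xi(dx_i')=z^{p\mu_i}\beta_i$. Hence, with $g$ denoting the substitution $x\mapsto x+\kappa$, we can write
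\[
\beta_i=g(\gamma_i),
\]
where the terms of $\beta_i$ have $z$-exponent at least $0$, and a term of $\gamma_i$ of weight $m$ and excess $e$ has $z$-exponent at most $m-e-p\mu_i$.

Order the bidegrees (weight, excess) lexicographically. Then $g$ is the sum of the identity, the Lie derivative $L_{\kappa'}$, which has bidegree $(0,\epsilon)$, and terms of larger bidegree. Let $x_i$ be high. The lowest components of $\beta_i$ and $\gamma_i$ agree, so their bidegree $(m,e)$ satisfies $m-e\ge p\mu_i$. It is at most $(p\mu_i,0)$, the bidegree of $x_i^{p-1}dx_i$. Thus the lowest component $\beta_i^0$ has bidegree $(p\mu_i,0)$, and involves neither $z$ nor the low variables. Comparing $z$-exponents, the components of bidegree $(p\mu_i,e)$ with $0<e<\epsilon$ are zero.

In bidegree $(p\mu_i,\epsilon)$, the difference $\beta_i-\gamma_i$ equals $L_{\kappa'}\beta_i^0$. By~\eqref{equation:normal}, the $z$-exponents of the latter lie strictly between $-\epsilon$ and $0$, whereas those of $\beta_i$ and $\gamma_i$ do not. Hence $d\langle\beta_i^0,\kappa'\rangle=L_{\kappa'}\beta_i^0=0$, and so $\langle\beta_i^0,\kappa'\rangle\equiv0\bmod J$. Take the coefficient of a suitable monomial in $z$ and the low variables. This gives a nonzero vector field $\eta$ in the high variables, of negative weight and of degree less than $p$, with
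\begin{equation}
\label{equation:killed}
\langle\beta_i^0,\eta\rangle\equiv0\bmod J\qquad\text{for all high }x_i.
\end{equation}

This is impossible, by induction on the number of high variables. Each $\beta_i^0$ is $x_i^{p-1}dx_i$ plus an exact form, so the determinant of these forms contains the monomial $\prod x_i^{p-1}$. By~\eqref{equation:killed}, the determinant kills $\eta$ modulo $J$, so $\eta$ vanishes at the origin. If $x_r$ has the least weight, then $\eta(x_r)$ has smaller weight, so it is constant, hence zero. Divide $\eta$ by the largest possible power of $x_r$, and set $x_r=0$. The result is nonzero and satisfies~\eqref{equation:killed} in the remaining variables.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:nonfree}]
Let $S$ be the completion of the total space of $\calO_{\PP^1}(-1)$ along its zero section, with charts $(z,t)$ and $(z^{-1},zt)$, and let $S_N$ be defined by $t^{N+1}=0$. A map $g\colon S_N\to Q$ that extends $f$, or a deformation of one over a local Artin ring, is given by functions $x_i$ and $x_i'$ on the two charts that satisfy~\eqref{equation:gluing}.

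We claim that $t^{\mu_i^+}$ always divides $x_i$. Suppose that $t^{\min\{\mu_i^+,k\}}$ divides $x_i$ for all $i$. For $\mu_i>k$, let $c_i$ and $c_i'$ be the coefficients of $t^k$ in $x_i$ and of $(zt)^k$ in $x_i'$. By Lemma~\ref{lemma:normal}, $c_i'-z^{\mu_i-k}c_i$ is a combination of the $c_l$ with coefficients in the maximal ideal of the Artin ring. Since $\calO(k-\mu_i)$ has no sections, the $c_i$ vanish modulo each power of that ideal. The claim follows by induction on $k$.

The case $N=0$ shows that evaluation at a point of $\PP^1$ is not dominant on the deformations of $f$. So none of them is free, and we may take $f$ general in a component of $\Hom(\PP^1,Q)$. Set $\ell\ce\sum\mu_i^+>0$, and fix $N\ge\max\mu_i$.

For $g\colon S\to Q$ extending $f$, the forms $t^{-\mu_i^+}dx_i$ span a vector bundle $\calE\supseteq g^*\Omega_Q$ on $S$. Indeed, differentiating~\eqref{equation:gluing} and using Lemma~\ref{lemma:normal}, one sees that the two charts give the same lattice, and that there is an exact sequence
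\begin{equation}
\label{equation:lattice}
0\longrightarrow\bigoplus_{\mu_i\le0}\calO(\mu_i)\longrightarrow\calE|_{\PP^1}\longrightarrow\bigoplus_{\mu_i>0}\calO\longrightarrow0,
\end{equation}
whose first term is the image of $g^*\Omega_Q$. By the claim, deformations of $g|_{S_N}$ are governed by the sheaf $\calE^\vee/t^{N+1}g^*T_Q$. This is an iterated extension of the bundles $\calO(k-\mu_i)$ with $\mu_i^+\le k\le N$, so it is globally generated and has no $H^1$. Thus $\Hom(S_N,Q)$ is smooth at $g|_{S_N}$. Let $\calG$ be a small dense open subset of the component that contains the composition $S_N\to\PP^1\to Q$.

Restrict the members of $\calG$ to the fiber $z=0$, and consider the arcs on a chart of $Q$ whose $N$-jets arise this way. An irreducible component of this set is a cylinder. By global generation, its tangent space at a general arc $\gamma$ is the lattice $\calE_\gamma^\vee$, where $\calE_\gamma\ce\calE|_{z=0}$. The order of vanishing along the general arc is a multiple $v$ of a divisorial valuation \cite[Theorem~2.7]{ELM}. For each function $h$, the order of $h$ is constant near $\gamma$ in the cylinder, so $\dlog h$ is integral on $\calE_\gamma^\vee$. Hence
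\begin{equation}
\label{equation:inclusion}
\gamma^*\Omega_Q\ \subseteq\ \gamma^*\Omega_v\ \subseteq\ \calE_\gamma,
\end{equation}
where the first lattice has colength $\ld(v)$ in the second, and $\ell$ in the third.

All of this concerns jets of bounded order, so it holds modulo $p$. There, each member of $\calG$ extends to a map $g\colon S\to Q$ with any prescribed extension of its arc, since $f^*T_Q(k)$ is globally generated for $k>N$. We claim that $\xi$ preserves $\calE$. If it had a pole of order $k\ge1$, its leading term would be a nonzero map
\[
F^*(\calE|_{\PP^1})\longrightarrow\calE|_{\PP^1}\otimes\calO(-k)
\]
that kills the image of $g^*\Omega_Q$. By~\eqref{equation:lattice}, there is no such map.

Taking determinants, $v(s)\ge(p-1)\ell$. So $\ld(v)\ge\ell$ by~\eqref{equation:lc}, and the second inclusion in~\eqref{equation:inclusion} is an equality. Thus $\xi$ preserves $\gamma^*\Omega_v$ for arcs $\gamma$ through general points of the divisor of $v$, which means that $v$ is compatible.
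\end{proof}

\section{Cones on which rational curves are free}
\label{section:free}

Let $X=\Spec R$ be a klt cone of dimension $d+1\ge3$ that is factorial and simply connected at its vertex $x$, with $\Gm$ acting faithfully and $\xi$ homogeneous. Assume that the stack $[(X\setminus\{x\})/\Gm]$ has quotient singularities, and let $Q$ be its canonical smooth stack. Then $Q$ is a simply connected Fano stack of dimension $d$, its Picard group is generated by $\calO(1)$, and $\xi$ restricts to a regular Cartier splitting on it. In particular $H^0(Q,\Omega^b)\cong\overline{H^b(Q,\calO)}=0$ for $b>0$.

\begin{proposition}
\label{proposition:free}
If $f^*T_Q$ is nef for each $f\colon\PP^1\to Q$, then $X$ has a vector field that does not vanish at $x$.
\end{proposition}

Bend and break on orbifolds is used in \cite{CT,LZ}; we include the form that we need. A \emph{teardrop} is a nonconstant representable map to $Q$ from $\PP^1$ with one marked point, which is a stacky point of some order $m\ge1$. Consider the teardrops of least degree. They form a proper stack of twisted stable maps \cite{AV}: a reducible limit would have an unmarked end component, which is a teardrop, and so carries the entire degree; the rest would then be unstable. Let $\calK$ be a connected component of this stack, $\calC\to\calK$ the universal curve, $\Sigma\subset\calC$ the marking, and $\calC^\circ\ce\calC\setminus\Sigma$. Evaluation at the marking maps $\calK$ to a component $I$ of the rigidified inertia stack. A subscript $q$ denotes the fiber over $q\in I$.

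\begin{lemma}
\label{lemma:teardrop}
Teardrops exist, and each map $\calC_q^\circ\to Q$ is quasi-finite.
\end{lemma}

\begin{proof}
We first prove quasi-finiteness, over $\CC$ or modulo $p$. If it fails, base change gives a $\PP^1$-bundle over a complete curve in $\calK_q$, with two distinct sections that are contracted by the map to the coarse space of $Q$. The sections are then numerically equivalent, and have square zero by the Hodge index theorem. So the Stein factorization is a map to a curve, with the sections as fibers. Each ruling maps to this curve with two points of total ramification, hence by a power map. The family of stable maps is therefore constant, which contradicts the quasi-finiteness of twisted stable maps over stable maps \cite{AV}.

Modulo $p$, take a nonconstant map from a smooth projective curve to $Q$. After composing with a power of Frobenius, it deforms with one point fixed. By rigidity \cite{Mo}, some limit of the graphs acquires rational trees, whose end components are teardrops. Let $f$ be a teardrop of least degree. By \cite{MT}, one has $f^*T_Q=\bigoplus\calO(a_i)$ with $a_i\in\frac1m\ZZ$. The sheaf of sections of $\calO(a)$ vanishing at the marking has Euler characteristic $\lceil a\rceil$, and the marked curve has a two-dimensional automorphism group. Hence
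\begin{equation}
\label{equation:dimension}
d\ \ge\ \dim\calC_q\ \ge\ \sum\lceil a_i\rceil-1.
\end{equation}
The degree is thus bounded independently of $p$, so teardrops exist over $\CC$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:free}]
The domain of a teardrop is covered by $\PP^1$, so $a_i\ge0$ for all $i$. Hence $\calK\to I$ and $\calC^\circ\to Q$ are smooth, and the second inequality in~\eqref{equation:dimension} is an equality. Modulo $p$, let $U\subseteq Q$ be the open set where $\xi\colon F^*\Omega_Q\to\Omega_Q$ is bijective. The equation $\xi(\alpha)=\alpha$ defines a closed substack of the cotangent bundle that is \'etale over $Q$. If $f$ meets $U$, then $\xi$ is injective on $H^0(f^*\Omega_Q)$, so this space has a basis of fixed forms.

\emph{Step 1: the general member of $\calK$ has all $a_i>0$.} Suppose that $b>0$ of the $a_i$ are zero. The trivial summand of $f^*\Omega_Q$ defines a rational map from $\calC$ to the Grassmann bundle of $b$-planes in $\Omega_Q$. Modulo $p$, let $Q^\sharp\to Q$ be the \'etale stack of $b$-dimensional $\FF_p$-spaces of fixed forms. Over a dense open subset of $\calK$, the rational map factors through a morphism to $Q^\sharp$, defined on the entire curves. So the function field of its image is finite over that of $Q$. Let $Q'$ be the normalization of $Q$ in this field.

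The map $\calC\to Q$ factors through a surjection onto $Q'$. The finite map $Q'\to Q$ is \'etale on the image of $\calC^\circ$, since $\calC^\circ\to Q$ is smooth. It is also \'etale at the generic point of the image of $\Sigma$, because of the factorization through $Q^\sharp$. Hence it is \'etale in codimension one, so it is \'etale, and $Q'=Q$. The $b$-planes therefore define a saturated subsheaf of $\Omega_Q$. This subsheaf becomes the tautological subbundle on the relevant component of $Q^\sharp$, so it is a trivial subbundle along the general teardrop. Its determinant has degree zero, and hence is trivial. This contradicts $H^0(Q,\Omega^b)=0$.

\emph{Step 2: for general $q$, the map $\calC_q^\circ\to Q$ is \'etale.} As $df\neq0$, some $a_i$ exceeds $1$. So Step~1 and~\eqref{equation:dimension} give $\dim\calC_q=d$. Call $f$ \emph{special} if some $a_i$ is zero. The map $\calC_q^\circ\to Q$ is \'etale along $f$ if $f$ is not special, and nowhere \'etale along $f$ otherwise. So the special members of $\calK_q$ form a divisor, possibly empty.

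Suppose it is nonempty for general $q$. Let $f$ be general in a component of the special locus that dominates $I$, and choose $0\neq\alpha\in H^0(f^*\Omega_Q)$. The members of this component over $q$ sweep out a divisor in $Q$, by Lemma~\ref{lemma:teardrop}. Its tangent spaces along $f$ are killed by $\alpha$, since $\alpha$ kills the sections of $f^*T_Q$ that vanish at the marking. But $\alpha$ does not vanish on $T_qI$, so moving $q$ moves $f$ out of this divisor. Thus the special teardrops dominate $Q$, and one of them meets $U$ modulo $p$. It carries a nonzero fixed form. Since fixed forms are \'etale over $Q$, all nearby teardrops carry one as well, contradicting Step~1.

\emph{Step 3.} Fix a general $q$, write $\bar q$ for its image in $Q$, and replace $\calK_q$ by a connected component. Then $\calC_q\to Q$ is proper and \'etale over $Q\setminus\{\bar q\}$, which is simply connected since $d\ge2$. The generic stabilizers are trivial, so it is an isomorphism there. The relative tangent bundle of $\calC_q\to\calK_q$ thus defines a subsheaf $\calO(e)\subseteq T_Q$. On $\calC_q$, the relative tangent bundle is $\calO(e)\otimes\calO(k\Sigma_q)$ for some $k$. Its restriction to the contracted divisor $\Sigma_q$ is the normal bundle, which is not numerically trivial, so $k=1$. Hence $\calO(e)$ has degree $(1+\frac1m)-\frac1m=1$ on the teardrops, and $e>0$.

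Since $R$ has depth at least three, $H^1(Q,\calO(-e))=0$, so this section of $T_Q(-e)$ lifts to a vector field $\eta$ of degree $-e$ on $X$. It is locally nilpotent, and we may assume that its general orbit $\gamma\colon\Aff^1\to X$ avoids $x$. This orbit covers the image of a teardrop, with at most one point omitted. Let $j$ be sufficiently divisible, and $h\in R_{ej}$ general. Then $h$ vanishes at $j$ distinct points of the teardrop, all covered by $\gamma$. So the polynomial $h\circ\gamma$ has degree at least $j$, and $\eta^j(h)\in R_0$ is a nonzero constant. Hence $\eta(x)\neq0$.
\end{proof}

\section{Log terminal singularities}
\label{section:proof}

\begin{theorem}
\label{theorem:smooth}
A liftable klt germ that is factorial and simply connected is smooth.
\end{theorem}

\begin{proof}
Let $(X,x)$ be a counterexample of least dimension $n$. Since klt surfaces have quotient singularities, $n\ge3$. Every vector field on $X$ vanishes at $x$. Otherwise the germ is a product $X'\times\Aff^1$, formally and hence by \cite{Ar} \'etale locally, and $X'$ is a smaller counterexample.

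We note a consequence of minimality.
\begin{itemize}
\item[$(*)$] Let $(Y,y)$ be a klt germ with a regular Cartier splitting. Suppose it has dimension less than $n$, or is the product of such a germ and $\Aff^1$. Then it is a quotient singularity, or it has a compatible valuation whose center contains $y$.
\end{itemize}
Indeed, the universal quasi-\'etale cover is finite \cite{Br}. If it is factorial, then it is smooth, by Lemma~\ref{lemma:permanence} and minimality. Otherwise, its class group is nonzero and torsion-free, so Lemma~\ref{lemma:sources}\,\eqref{sources:b} gives a compatible valuation, which we restrict to $Y$.

\emph{Step 1: no regular Cartier splitting on the germ has a compatible prime divisor through~$x$.} The number of such divisors is bounded, since their sum is log canonical. Choose a representative and $\xi$ for which the number $k$ is greatest, and suppose $k\ge1$. Apply Proposition~\ref{proposition:euler} to $\fraka=(t)$, where $t\ce t_1\cdots t_k$ is the product of their equations. Use bars for leading forms in $S$.

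The element $\bar t^{\,p-1}$ divides $\bar s$, so $\bar t$ is reduced by~\eqref{equation:lc}. Since $\delta(t_i)\in t_i^pR$, the components of $\dv(\bar t)$ are compatible with the induced splitting. Each $\bar t_i$ has positive degree, because $W\subseteq\dv(t_i)$. So $\Spec S$ has at least $k$ compatible prime divisors through $x$ with equations of positive degree. If $\dim W>0$, then $W$ is smooth at $x$ by Proposition~\ref{proposition:fibration}\,\eqref{fib:a} and minimality. Part \eqref{fib:b} of that proposition gives one more compatible divisor, contrary to the choice of $k$.

So $\Spec S$ is a cone. As $w$ is a log canonical place, $\bar s$ and $\bar t^{\,p-1}$ have the same degree, and so differ by a scalar. Hence Lemma~\ref{lemma:fixed} applies to $\Omega(\log\dv(\bar t))$, and a torus of rank $n$ acts faithfully on $\Spec S$. A factorial toric variety is smooth, a contradiction.

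\emph{Step 2: a nontrivially $\NN$-graded representative, with $x$ in the fixed locus, is a cone.} This follows from Step~1, Proposition~\ref{proposition:fibration}, and minimality. Consequently, if $X$ is a cone, its grading is not part of a faithful action of a torus of rank two. For the weights of such a torus span a two-dimensional pointed cone, and a cocharacter supporting one of its edges gives an $\NN$-grading with $R_0\neq\CC$.

\emph{Step 3: the germ is represented by a cone.} By Proposition~\ref{proposition:euler} and Step~2, it suffices to find a valuation whose center contains $x$, and which is compatible with some regular Cartier splitting. The locus of non-quotient singularities is closed and contains $x$. If $x$ is an isolated point of it, use Proposition~\ref{proposition:isolated} and Lemma~\ref{lemma:sources}\,\eqref{sources:a}.

Otherwise, let $Z$ be a positive dimensional component of this locus through $x$. Modulo $p$, only finitely many subvarieties are compatibly split by $\phi$, see \cite{Sc}, and the center of each compatible valuation is among them. Choose a general point $y\in Z$ whose reductions avoid those that do not contain $Z$. By Lemma~\ref{lemma:generic}, some vector field does not vanish at $y$, so $(X,y)$ is a product with $\Aff^1$. Now $(*)$ gives a compatible valuation whose center contains $y$. The center then contains $Z$, and hence $x$.

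\emph{Step 4: let $X$ be a cone and $\xi$ homogeneous; then each $\Gm$-invariant compatible valuation centered on $X$ has center $\{x\}$.} Suppose $v$ has a larger center. Let $\lambda$ be the valuation given by the grading, and set $a\ce\ld(\lambda)=\deg\omega>0$. By Lemma~\ref{lemma:finite}, the maximum
\[
\rho\ce\max\{v(h)/\deg h\ \mid\ h\in R\text{ homogeneous and nonconstant}\}
\]
is attained, and is the same modulo $p$. Taking $h=s$ shows that $\rho\ge\ld(v)/a$.

If $\rho>\ld(v)/a$, then $\lambda$ is not a log canonical place of the pair attached to $v$ in \S\ref{subsection:places}, since $c\,\lambda(\fraka)=\ld(v)/\rho<a$. So Proposition~\ref{proposition:euler} gives a place $w\neq\lambda$, which is invariant because the pair is. The degree zero part of $\eta$ is diagonalizable on each $R_i$, and splits the filtration by $w$. This gives a torus of rank two, contradicting Step~2.

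Suppose $\rho=\ld(v)/a$, and work modulo $p$. The homogeneous elements $h$ with $v(h)\ge\rho\deg h$ span a subring $P$ of $R$. It contains $s$, and $\delta(h)\in P$ for each such $h$, by~\eqref{equation:compatible}. The invariant valuation given on homogeneous elements by $v(h)-\rho\deg h$ is trivial on $P$, but not on $R$. So $P$ has transcendence degree less than $n$, and the sheaf $\calF$ of vector fields that kill $P$ has rank $r\ge1$. By~\eqref{equation:delta}, $\xi$ induces a map on $\calF^\vee$ in codimension one.

We claim that its determinant $D$ is a unit along each prime divisor. This is clear unless the divisor lies in $\dv(s)$. In that case, let $t$ be a uniformizer. The order of $s$ along $t$ is between $1$ and $p-1$, and $\calF(s)=0$, so $\calF$ preserves the ideal $(t)$. Choose local functions $y_i$ such that $dy_1,\dots,dy_r$ is a basis of $\calF^\vee$. The dual basis $\partial_i$ consists of commuting fields with $\partial_i^p=0$. By~\eqref{equation:delta}, $D$ differs from $(y_1\cdots y_r)^{p-1}$ by an element $\sum\partial_i(g_i)$. Hence $(\partial_1\cdots\partial_r)^{p-1}(D)=\pm1$, so $D\notin(t)$, as claimed.

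By Lemma~\ref{lemma:fixed}, $\calF$ contains a nonzero field $\theta$ of degree zero with $\theta^p=\theta$. It kills $s$, whereas the Euler field multiplies $s$ by $(p-1)a\neq0$. The two fields are independent, so we again get a torus of rank two, contradicting Step~2.

\emph{Step 5.} Let $V$ be a normal variety that is quasi-\'etale over $[(X\setminus\{x\})/\Gm]$, and on which $\calO(1)$ is trivial, so that $V\times\Gm$ is quasi-\'etale over $X$. By~\eqref{equation:delta}, a compatible valuation centered on $V$ extends to an invariant compatible valuation on $V\times\Gm$. Its restriction to $X$ is excluded by Step~4, so there is none. By $(*)$, the stack has quotient singularities. By Proposition~\ref{proposition:nonfree}, the hypothesis of Proposition~\ref{proposition:free} holds. So some vector field on $X$ does not vanish at $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
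Assume \eqref{main:a}, and use the given dense set of closed points in \S\ref{subsection:reduction}, so that $X$ is liftable. By \cite{Br}, a germ of $X$ has a finite universal quasi-\'etale cover $X_1$. By \cite{BM}, the spectrum $X_2$ of the Cox ring of $X_1$ is klt, factorial, and simply connected at its distinguished fixed point, and $X_1$ is the quotient of $X_2$ by a torus. Lemma~\ref{lemma:permanence} shows that $X_2$ is liftable, so it is smooth at that point by Theorem~\ref{theorem:smooth}. Linearizing the torus action, $X_1$ is \'etale locally toric. This is \eqref{main:c}.

An affine toric ring is a direct summand of a smooth $\ZZ$-algebra. The property passes to \'etale extensions, and to invariants of a finite group once its order is inverted. So \eqref{main:c} implies \eqref{main:d}.

Assume \eqref{main:d}, with $A$ enlarged so that it is smooth over $\ZZ$ and the \'etale charts are defined over it. Each geometric closed point $A\to k$ lifts to $A\to W_2(k)$. The resulting lift of $X$ has a Frobenius lift \'etale locally, by \cite[Proposition~2.2]{JS}. The obstruction to a Frobenius lift lies in $\operatorname{Ext}^1(L_{X/k},F_*\calO_X)$, see \cite{Zd}, and its vanishing is an \'etale local condition on the affine scheme $X$. This gives \eqref{main:b}, which implies \eqref{main:a}.
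\end{proof}

\section{Invariant rings, direct summands, and projective varieties}
\label{section:applications}

\begin{proof}[Proof of Corollary~\ref{corollary:semisimple}]
Set $X\ce\Spec\CC[V]^G$. Since $G$ is connected and has no nontrivial characters, each invariant prime divisor of $V$ is defined by an invariant. Hence $X$ is factorial, and the preimage in $V$ of its singular locus has codimension at least two. The general fiber of $V\to X$ is irreducible, so the smooth locus of $X$ is simply connected. As $X$ is a cone with rational singularities, its germ at the vertex is klt and simply connected, and is factorial by \cite{Fl}. If $X$ has dense F-liftable type, it is smooth at the vertex by Theorem~\ref{theorem:smooth}, so $\CC[V]^G$ is a polynomial ring. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:summand}]
Embedding $\ZZ_p$ in $\CC$ for one such $p$, we see that $R\otimes_\ZZ\CC$ is a direct summand of a polynomial ring, so it is of klt type \cite{Zh}. It has dense $F$-liftable type by \cite[Proposition~2.2]{JS}. Now use Theorem~\ref{theorem:main}.
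\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:projective}]
The cone $X$ given by the section ring of an ample line bundle on $Y$ is of klt type \cite{SS}. Modulo $p$, the variety $Y$ is projective and Frobenius split, so Frobenius is bijective on each $H^i(Y,\calO_Y)$, and $H^1(Y,F_*\calO_Y/\calO_Y)=0$. The proof of Lemma~\ref{lemma:permanence}\,\eqref{perm:c} then shows that $X$ is liftable.

By the proof of Theorem~\ref{theorem:main}, the universal quasi-\'etale cover $X_1$ is a cone whose germ at the vertex is toric. Maximal tori in the automorphism group of the completed local ring are conjugate, so the grading lies in a torus of rank $\dim X_1$. This torus preserves the graded components, and hence acts on $X_1$. Thus the projective variety $Y_1$ underlying $X_1$ is toric. Since $X_1\dashrightarrow Y$ is smooth in codimension one, the Galois cover $Y_1\to Y$ is quasi-\'etale.

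Finally, suppose $Y$ is the image of a projective toric variety. It is of Fano type by \cite{FG}. The Stein factorization is a finite map from a toric variety onto $Y$, and the trace splits it once its degree is inverted. So $Y$ has open $F$-liftable type by \cite[Theorem~3.3.6]{AWZ}.
\end{proof}

\end{document}
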